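\documentclass[oneside]{amsart}
\usepackage{enumerate,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{2^\omega}
\newcommand{\Pset}{\omega^\omega}
\newcommand{\nset}{\omega_+}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\seq}[1]{\langle#1\rangle}
\newcommand{\cyl}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\subs}{\subseteq}
\newcommand{\rest}{{\restriction}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\alg}{\mathbb{B}}
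\newcommand{\SEQ}{\mathbb{S}}
\newcommand{\closs}{\overline s}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\smz}{\boldsymbol{\mathsf{Smz}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\non}{\mathsf{non}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\cov}{\mathsf{cov}}
\DeclareMathOperator{\cof}{\mathsf{cof}}
\newenvironment{enum}{\begin{enumerate}[\rm(i)]}{\end{enumerate}}
\newenvironment{cproof}{\noindent$\boldsymbol\vdash$}{\hfill$\boldsymbol\dashv$\par\smallskip}

\begin{document}
\title[Strong measure zero and Maharam algebras]
{The cofinality of strong measure zero and Maharam algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of reals has \emph{strong measure zero} if it is dominated by every sequence $s$
decreasing to zero, that is, if it can be covered by sets $E_n$ with $\diam E_n<s_n$.
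We show that the ideal of these sets may consistently have cofinality $\omega_1$, which
solves a problem of Fremlin. In fact, its four cardinal invariants can be forced to equal
any regular uncountable cardinal below $\bb$. The proof matches dominated sets with gauges
in an extension by a Maharam algebra, obtained from a transfinite variant of Talagrand's
submeasure. The countably generated version of this algebra adds neither a Cohen nor a
random real, which answers a question of Prikry.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the least size of a base of the ideal of strong measure zero
sets. Following Borel~\cite{Borel}, a set $X$ of reals has \emph{strong measure zero} if for
every sequence $\seq{s_n}$ of positive numbers it can be covered by sets $E_n$ with
$\diam E_n<s_n$. In the language of Zindulka, Nowakowski and Villanueva-Segovia~\cite{ZNV},
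these are the sets dominated by all sequences. They form a $\sigma$-ideal, denoted by $\smz$.

This ideal need not have a Borel base, and its cofinality is hard to locate.
Yorioka~\cite{Yorioka} proved that $\cof\smz$ can be larger, and also smaller, than the
continuum. His methods were developed by Cardona and Mej\'\i a~\cite{CM} and by Brendle,
Cardona and Mej\'\i a~\cite{BCM}, who separated the four cardinal invariants of $\smz$.
Little is known about lower bounds in ZFC. Fremlin~\cite[534Z]{Fremlin5} asked whether
$\cof\smz$ can be $\omega_1$, and \cite{CM} asks whether it is always at least the cofinality
of the Lebesgue null ideal $\NN$. As far as we know, no model of $\cof\smz<\cof\NN$ has been
found.

We answer both questions. For every regular uncountable $\kappa<\bb$ there is a ccc forcing
extension in which
\[
  \add\smz=\cov\smz=\non\smz=\cof\smz=\kappa<\bb.
\]
In particular, $\cof\smz=\omega_1$ is consistent.

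Part of the proof has a parallel in~\cite{ZNV}, where the invariants of dominated sets are
computed by two devices. The first matches sequences with gauges: if $\sum_n\phi(s_n)<\infty$,
then $\closs$-dominated sets are null for the Hausdorff measure with gauge $\phi$,
see~\cite[Theorem 2.5]{ZNV}. The second is the union theorem for Kwela sets
\cite[Theorem 7.10]{ZNV}, which originates in~\cite{Kwela}. Each member of a long family
resists covers at some rate of its own; one passes to a rate common to the whole family;
and then no single cover can serve all the members. Our argument is similar, with single reals in
place of Kwela sets. We build an increasing chain of models $\seq{V_\alpha:\alpha<\kappa}$
whose reals have strong measure zero, such that every real outside $V_\alpha$ has a gauge
that keeps it out of all fine enough covers from $V_\alpha$. Since $\kappa<\bb$, one sequence
suits $\kappa$ many gauges. It follows that the chain generates $\smz$.

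The separate ingredients have precedents. Pawlikowski~\cite{Pawlikowski} used a chain of
models to make $\cov\smz$ small. Goldstern, Judah and Shelah~\cite{GJS} gave the old reals
strong measure zero without adding unbounded reals. That new reals avoid fine old covers is
familiar from random extensions, cf.~\cite{JSW}. The difficulty is to have all three at once
while $\bb>\omega_1$. This is achieved by a new Maharam algebra.

Section~\ref{sec:back} collects the notation and introduces a notion of porosity in which the
size of a hole is measured by a submeasure.

Section~\ref{sec:core} constructs a submeasure for which porous sets are small. The method is
that of Talagrand's solution of Maharam's problem~\cite{Talagrand}, which builds on work of
Roberts~\cite{Roberts} and Farah~\cite{Farah}. From these papers we take the covers by weighted
sets with many holes, the form of the weights, the downward recursion and the final limit.
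We make three changes. The coordinates are indexed by an arbitrary limit ordinal; a member of
a cover is paid for only on an event decided before its first hole; and the required size of
holes tends to infinity with the level. In Section~\ref{sec:exh} the submeasure is shown to be
exhaustive. Talagrand's theorem is not assumed, and indeed follows.

Section~\ref{sec:random} gives a second application. Prikry asked whether it is consistent that
every nontrivial ccc forcing adds a Cohen or a random real, see~\cite{Velickovic}.
For Suslin forcings, results of Shelah~\cite{Shelah} and Veli\v ckovi\'c~\cite{Velickovic}
reduce the problem to Maharam algebras. Talagrand's algebra is not a measure algebra, but to
our knowledge it has remained open whether every atomless Maharam algebra adds a random real.
We prove that our algebra with $\omega$ coordinates adds none, so the answer to Prikry's
question is negative.

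Section~\ref{sec:dom} carries out the argument with gauges described above, and
Section~\ref{sec:invar} derives the values of the cardinal invariants. There we also check
that $\cof\smz=\omega_1$ is impossible unless $\bb>\omega_1$.

\section{Background}\label{sec:back}
We write $\nset=\omega\setminus\{0\}$. The Cantor set $\Cset$ carries the usual product measure
$\lambda$ and the metric $2^{-n}$, where $n$ is the first place at which two points differ.
The cylinder determined by a binary string $t$ is denoted by $\cyl t$; its diameter is
$2^{-\abs t}$. For forcing, for the invariants $\add$, $\cov$, $\non$, $\cof$ and for
Cicho\'n's diagram we refer to~\cite{BJ}.

\subsection*{Dominated sets}
\begin{defn}[cf.~\cite{ZNV}]
Let $\SEQ$ consist of the sequences $\seq{s_n:n\in\nset}$ that strictly decrease to $0$.
\begin{itemize}
\item For $S\subs\SEQ$, a set is \emph{$S$-dominated} if for every $s\in S$ it has a cover
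$\seq{E_n:n\in\nset}$ with $\diam E_n<s_n$ for all $n$.
\item For $s\in\SEQ$ put $\closs=\{\seq{s_{kn}:n\in\nset}:k\in\nset\}$.
\item $\smz(X)$ is the ideal of $\SEQ$-dominated subsets of $X$, and $\smz=\smz(\Cset)$.
\end{itemize}
\end{defn}
A \emph{gauge} is a nondecreasing right-continuous function $\phi:[0,\infty)\to[0,\infty)$
that vanishes exactly at $0$. The next lemma is a special case of \cite[Lemma 2.4]{ZNV}.
\begin{lem}\label{large}
Let $h:\nset\to\omega$ be strictly increasing and $s_n=2^{-h(n)}$. If $X\subs\Cset$ is
$\closs$-dominated, then there are strings $t_n$ of length $h(n)$ such that every $x\in X$
extends $t_n$ for infinitely many $n$.
\end{lem}
\begin{proof}
For each $k\in\omega$ cover $X$ by sets $E^k_j$, $j\in\nset$, with $\diam E^k_j<s_{2^{k+1}j}$.
For $n=2^k(2j-1)$ choose $t_n$ so that $E^k_j\subs\cyl{t_n}$.
\end{proof}

\subsection*{Submeasures}
A \emph{submeasure} on a Boolean algebra is a monotone subadditive function $\nu$ into
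$[0,\infty]$ with $\nu(0)=0$. It is \emph{exhaustive} if $\nu(E_i)\to0$ for every disjoint
sequence $\seq{E_i}$. Equivalently, for every increasing sequence $\seq{U_i}$ and every $\eps>0$
there is $i^*$ such that $\nu(U_i\setminus U_{i^*})\leq\eps$ for all $i$.
\begin{lem}\label{branches}
If $\mu$ is an exhaustive submeasure on the clopen subsets of $\Cset$ and $\eps>0$, then the
tree $\{t:\mu\cyl t>\eps\}$ has only finitely many infinite branches.
\end{lem}
\begin{proof}
Every infinite subset of $\Cset$ meets infinitely many pairwise disjoint cylinders.
\end{proof}
\begin{thm}[{see \cite[\S393]{Fremlin3}}]\label{completion}
Let $\nu$ be a finite exhaustive submeasure on a Boolean algebra. Identify $a$ and $b$ when
$\nu(a\mathbin\triangle b)=0$, and let $\alg$ be the completion in the metric
$\nu(a\mathbin\triangle b)$. Then $\alg$ is a complete Boolean algebra, $\nu$ extends continuously
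to a strictly positive submeasure on $\alg$, and the supremum of every increasing sequence is
its metric limit. Moreover, $\alg$ is ccc and weakly distributive.
\end{thm}
Such an algebra is called a \emph{Maharam algebra}. As a forcing it is $\Pset$-bounding:
every new function in $\Pset$ lies below an old one. The extended submeasure is countably
subadditive, so the Borel--Cantelli Lemma holds: if $\sum_n\nu(b_n)<\infty$ for a sequence
$\seq{b_n}$ from the ground model, then a generic filter contains $b_n$ for only finitely
many $n$.

\subsection*{Porous sets}
Throughout, $\kappa$ is a nonzero limit ordinal. Write each $\xi<\kappa$ as $\delta+n$, where
$\delta$ is zero or a limit and $n\in\omega$, and let $A_\xi=\{0,1\}^n$. Put
\[
  T=\prod_{\xi<\kappa}A_\xi.
\]
Let $\BB$ be the algebra of clopen subsets of $T$, and let $\BB_\beta$ consist of those that
depend only on the coordinates below $\beta$. For $z,y\in T$ denote by $z*_\beta y$ the point
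that agrees with $z$ below $\beta$ and with $y$ elsewhere. The \emph{section} of $E\in\BB$ at
$(z,\beta)$ is
\[
  E[z,\beta]=\{y\in T:z*_\beta y\in E\}.
\]
It is a clopen set independent of the coordinates below $\beta$. For fixed $E$ and $\beta$ it
is determined by finitely many coordinates of $z\rest\beta$, so there are only finitely many
sections. Note that
\begin{equation}\label{sections}
  E[z,\beta][y,\gamma]=E[z*_\beta y,\gamma]\quad\text{whenever }\beta\leq\gamma.
\end{equation}
\begin{defn}
Let $\psi$ be a submeasure on $\BB$ and $\eta>0$.
\begin{itemize}
\item A \emph{window} is an interval $[\beta,\gamma)$ with $\beta<\gamma<\kappa$. It
\emph{begins} at $\beta$ and \emph{ends} at $\gamma$.
\item A \emph{$(\psi,\eta)$-hole} in $[\beta,\gamma)$ is a set $H\in\BB_\gamma$ such that
$\psi(H[z,\beta])>\eta$ for all $z\in T$.
\item A set $E\in\BB$ is \emph{$(\psi,\eta,n)$-porous} if there are $\beta_0<\dots<\beta_n<\kappa$
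such that each window $[\beta_i,\beta_{i+1})$ has a $(\psi,\eta)$-hole disjoint from $E$.
\end{itemize}
\end{defn}
Porous sets correspond to the thin sets of~\cite{Roberts,Talagrand}.

\section{The submeasure: core construction}\label{sec:core}
The goal of this section is the following theorem. Nothing else about the construction is
used later.
\begin{thm}\label{core}
There is a submeasure $\nu:\BB\to[0,1]$ with the following properties.
\begin{enum}
\item $\nu\{z:z(\xi)=t\}=1$ for all $\xi<\kappa$ and $t\in A_\xi$.
\item Let $E\in\BB$ and $\eta>0$, and let $P_j\in\BB_{\beta_j}$, where $\beta_j<\kappa$, be
finitely many pairwise disjoint sets. If $\nu(E[z,\beta_j])\leq\eta$ whenever $z\in P_j$, then
$\nu(E\cap\bigcup_jP_j)\leq2\eta$.
\item For every $\eps>0$ there is $K(\eps)\in\nset$ such that if $0<\eta<1$ and
$n\geq K(\eps)/\eta^2$, then $\nu(E)\leq\eps$ for every $(\nu,\eta,n)$-porous set $E$.
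\item If $k\in\nset$ and $T$ is covered by $16^k$ clopen sets, then one of them has submeasure
at least $2^{-k}$.
\end{enum}
\end{thm}

\subsection*{Traps}
For $k\in\nset$ define
\[
  c_k=8^k,\qquad L_1=16,\qquad N_k=L_k^{8k+1},\qquad L_{k+1}=16^{k+1}N_k,
\]
and define $\rho_k>0$ by $L_k^{\rho_k}=\sqrt2$. Thus $L_k\geq16^k$ and the numbers $\rho_k$
decrease.

Fix $p\in\nset$. We define submeasures $\psi_p\geq\psi_{p-1}\geq\dots\geq\psi_1$ on $\BB$ by
downward recursion, starting with $\psi_p(E)=\infty$ for all $E\neq\emptyset$.
\begin{defn}
Let $1\leq k<p$ and suppose that $\psi_{k+1}$ has been defined.
\begin{itemize}
\item A \emph{trap of level $k$} consists of ordinals $\beta_0<\dots<\beta_n<\kappa$ with
$1\leq n\leq N_k$, a $(\psi_{k+1},2c_k)$-hole $H_i$ in each window $[\beta_i,\beta_{i+1})$, and a
set $P\in\BB_{\beta_0}$, called its \emph{trigger}. The trap \emph{begins} at $\beta_0$ and its
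\emph{weight} is
\[
  w=2^{-k}(N_k/n)^{\rho_k}.
\]
\item A point \emph{triggers} the trap if it lies in $P$, and is \emph{caught} by it if it lies
in $P\setminus\bigcup_{i<n}H_i$.
\item A \emph{$k$-family} is a finite list of traps with levels in $[k,p)$. Its \emph{load at $z$}
is the total weight of the traps triggered by $z$. Its \emph{load} is the maximum of these
numbers over $z\in T$. The family \emph{catches} $E$ if every point of $E$ is caught by one of its
traps.
\item $\psi_k(E)$ is the infimum of the loads of $k$-families that catch $E$, where
$\inf\emptyset=\infty$.
\end{itemize}
\end{defn}
Clearly $\psi_k$ is a submeasure. The last clause describes $\psi_p$ as well, the only
$p$-family being the empty one. Traps with empty triggers are always discarded, so the weight
of a trap never exceeds the load of its family. A trap of level $r$ has weight at least
$2^{-r}$, and $2^{-r}(N_r/L_r)^{\rho_r}=c_r$. Hence
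\begin{equation}\label{many}
  \text{a trap of level $r$ and weight less than $c_r$ has more than $L_r$ windows.}
\end{equation}

The weights are designed so that most windows of a trap can be dropped at little cost.
Let $\FF$ be a $k$-family, $z\in T$ and $\sigma<\kappa$. Suppose that in each trap of $\FF$ we
have \emph{selected} a run of consecutive windows that begins at or after $\sigma$ and contains
at least the fraction $1/L_k$ of its windows. Keep only the selected windows, and replace their
holes and the triggers by their sections at $(z,\sigma)$. We call the result the \emph{cut} of
$\FF$ at $(z,\sigma)$.
\begin{lem}\label{cut}
In this situation,
\begin{enum}
\item the cut is a $k$-family, and its load at $y$ is at most $\sqrt2$ times the load of $\FF$ at
$z*_\sigma y$;
\item if $\FF$ has load $\ell$ and $\psi_k(E[z,\sigma])>\sqrt2\,\ell$, then there is $z'\in E$ that
agrees with $z$ below $\sigma$ and lies in a selected hole of every trap of $\FF$ that it triggers.
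\end{enum}
\end{lem}
\begin{proof}
(i) By~\eqref{sections}, the section of a selected hole is again a hole in the same window, with
the same parameters. The weight of a trap of level $r\geq k$ is multiplied by at most
$L_k^{\rho_r}\leq\sqrt2$.

(ii) By (i), some $y\in E[z,\sigma]$ is not caught by the cut. Let $z'=z*_\sigma y$.
\end{proof}

\subsection*{The main estimate}
We have to find a point that escapes a given family of traps. The traps that matter are
revealed only as the point is being built, so we use a step-by-step version of Roberts'
selection of disjoint windows.
\begin{lem}\label{main}
$\psi_k(T)\geq c_k$ for all $1\leq k\leq p$.
\end{lem}
\begin{proof}
We use downward induction, the case $k=p$ being trivial. Let $k<p$ and consider a $k$-family
of load less than $c_k$. Call its traps of level $k$ \emph{low} and the others \emph{high}.
Every point triggers fewer than $16^k$ low traps, while by~\eqref{many} every low trap has more
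than $16^k$ windows. For a high trap with $n$ windows put $m=\lceil n/L_{k+1}\rceil$.
By~\eqref{many} we have $n>L_{k+1}$, so $m<2n/L_{k+1}$ and
\begin{equation}\label{quota}
  16^kN_k\,m<n.
\end{equation}

We shall modify a point $z$ finitely many times. To \emph{steer at $\sigma$ into $E$} means the
following. Take the high traps that have at least $m$ windows beginning at or after $\sigma$,
select the first $m$ such windows in each, and replace $z$ by the point $z'\in E$ that
Lemma~\ref{cut}(ii) gives for this $(k+1)$-family. This is possible whenever
$\psi_{k+1}(E[z,\sigma])\geq2c_k$, and it does not change $z\rest\sigma$.

Start with any point and steer at $0$ into $T$; the induction hypothesis permits this.
Then go, in increasing order, through the ordinals $\sigma$ at which a window of a low trap
begins. A low trap with a window beginning at $\sigma$ is \emph{alive at $\sigma$} if the current
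point triggers it and lies in none of its earlier holes. This depends only on the coordinates
below $\sigma$, which will not change any more. Along the way, some windows of low traps are
declared \emph{targets}. The step at $\sigma$ is as follows.
\begin{itemize}
\item If no trap is alive at $\sigma$, do nothing.
\item Otherwise choose, among the windows $[\sigma,\gamma)$ of the traps alive at $\sigma$, one with
the least $\gamma$. If the most recent target ends in $(\sigma,\gamma]$, do nothing. If it does not,
or if there has been no target yet, declare the chosen window a target and steer at $\sigma$
into its hole.
\end{itemize}
From now on, $z$ is the final point.
\begin{claim}
No high trap catches $z$.
\end{claim}
\begin{cproof}
Each target is a window of a low trap triggered by $z$. So we have steered $q\leq16^kN_k$ times,
say at $0=\sigma_0\leq\sigma_1<\dots<\sigma_{q-1}$. Put $\sigma_q=\kappa$.
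Consider a high trap triggered by $z$. By~\eqref{quota} there is $i<q$ such that more than $m$ of
its windows begin in $[\sigma_i,\sigma_{i+1})$. The first $m$ of them were selected when we
steered at $\sigma_i$, and they all end before $\sigma_{i+1}$. The point obtained by that steering
agrees with $z$ below $\sigma_{i+1}$. Hence it triggers the trap and lies in one of these $m$
holes, and so does $z$.
\end{cproof}
\begin{claim}
No low trap catches $z$.
\end{claim}
\begin{cproof}
Call a target $[\sigma,\gamma)$ \emph{completed} if no target is declared at an ordinal in
$(\sigma,\gamma)$. In that case $z$ lies in its hole and its trap is never alive again. Thus each trap
has at most one completed target, and there are fewer than $16^k$ completed targets in all.
If a target is not completed, then by the rule above the next target ends earlier than it does.

Suppose that a low trap catches $z$, and let $[\beta,\gamma)$ be any of its windows. The trap is
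alive at $\beta$, so after the step at $\beta$ the most recent target ends in $(\beta,\gamma]$.
Passing to the next target as long as the present one is not completed, we arrive at a completed
target that ends in $(\beta,\gamma]$. Different windows of the trap yield different targets.
Hence there are more than $16^k$ completed targets, a contradiction.
\end{cproof}
Thus the family does not catch $T$.
\end{proof}
\begin{lem}\label{cylinder}
$\psi_1\{z:z(\xi)=t\}\geq1$ for all $\xi<\kappa$ and $t\in A_\xi$.
\end{lem}
\begin{proof}
Consider a $1$-family of load less than $1$. By~\eqref{many}, in each trap either at least a
quarter of the windows end at or before $\xi$, or at least a quarter begin after $\xi$.
Select such a run in each trap. Lemmas~\ref{cut}(ii) and~\ref{main}, applied with $\sigma=0$ and
$E=T$ to the traps of the first kind, give a point $z$ such that none of these traps catches any
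extension of $z\rest\xi$. Change $z(\xi)$ to $t$ and apply the two lemmas with $\sigma=\xi+1$ to
the remaining traps. The resulting point has value $t$ at $\xi$ and is not caught.
\end{proof}

\subsection*{Merging holes}
The next lemma says that the load needed before $\beta$ and the load needed after $\beta$
almost add up.
\begin{lem}\label{split}
Let $1\leq k\leq p$ and let $E\in\BB$ be caught by a $k$-family of load $\ell<c_k/2$.
Let $\beta<\kappa$, let $D\in\BB_\beta$ be a subset of $E$, and let $a$ be a real number with
$\sqrt2\,a<\psi_k(D)$. Then there is $z\in T$ such that $E[z,\beta]$ is caught by a $k$-family of
load at most $\sqrt2(\ell-a)$ all of whose traps begin after $\beta$.
\end{lem}
\begin{proof}
Using~\eqref{many}, divide the windows of each trap into three consecutive runs, each containing
at least the fraction $1/L_k$ of them. A trap is \emph{early} if its second run ends at or before
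$\beta$, and \emph{late} otherwise. Let $e(z)$ be the load of the early traps at $z$. Call $z$
\emph{safe} if it lies in a hole from the first two runs of every early trap that it triggers.
Both $e(z)$ and safety depend only on $z\rest\beta$.

Suppose that $z$ is safe. Then every point of $E$ extending $z\rest\beta$ is caught by a late trap.
Select the third runs of the late traps and cut at $(z,\beta)$. The cut catches $E[z,\beta]$, its
traps begin after $\beta$, and by Lemma~\ref{cut}(i) its load is at most $\sqrt2(\ell-e(z))$.
Since this is less than $c_k$, Lemma~\ref{main} gives $E[z,\beta]\neq T$. Therefore
\begin{equation}\label{unsafe}
  \text{no point of $D$ is safe.}
\end{equation}

It remains to find a safe $z$ with $e(z)>a$. If $a<0$, any safe point will do, and one is provided
by Lemmas~\ref{cut}(ii) and~\ref{main}, applied to $T$ and the first runs of the early traps.
So let $a\geq0$. Enumerate the early traps in the order in which they begin, and let $P_j$ and
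$w_j$ be the trigger and the weight of the $j$-th one. Put
\[
  e_j(z)=\sum\{w_i:i\leq j,\ z\in P_i\},\qquad P'_j=\{z\in P_j:e_j(z)\leq a\}.
\]
The function $e_j$ depends only on the coordinates below the beginning of the $j$-th trap, so
$P_j'$ may serve as its trigger. With these new triggers, the early traps have load at most $a$.
By Lemma~\ref{cut}(ii) there is $y\in D$ that lies in a hole from the first run of the $j$-th trap
whenever $y\in P'_j$. If $e(y)\leq a$, then $y$ is safe, contrary to~\eqref{unsafe}.
So there is a least $j$ with $e_j(y)>a$. Let $\sigma$ be the beginning of the $j$-th trap.

Return to the original triggers. Take the early traps whose second run begins at or after
$\sigma$, select these runs, and apply Lemmas~\ref{cut}(ii) and~\ref{main} to $T$ at $(y,\sigma)$.
Let $z$ be the resulting point. As $z\rest\sigma=y\rest\sigma$, we have $e(z)\geq e_j(y)>a$.
To see that $z$ is safe, we only need to look at an early trap, say the $i$-th, that is triggered
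by $z$ and whose first run ends before $\sigma$. Then $i<j$ and $y\in P_i$, whence $y\in P_i'$.
So $y$ lies in a hole from the first run of this trap, and so does $z$.
\end{proof}
\begin{lem}\label{merge}
Let $1\leq k<p$. If $H$ and $H'$ are $(\psi_{k+1},\eta)$-holes in $[\beta,\beta')$ and
$[\beta',\beta'')$, respectively, then $H\cup H'$ is a $(\psi_{k+1},\min(\sqrt2\,\eta,2c_k))$-hole in
$[\beta,\beta'')$.
\end{lem}
\begin{proof}
Since there are finitely many sections, $H$ and $H'$ are $(\psi_{k+1},\eta')$-holes for some
$\eta'>\eta$. Fix $y\in T$ and let $D=H[y,\beta]$ and $E=(H\cup H')[y,\beta]$. Then
$D\in\BB_{\beta'}$ and $\psi_{k+1}(D)>\eta'$, and by~\eqref{sections}
$\psi_{k+1}(E[z,\beta'])>\eta'$ for all $z$. If a $(k+1)$-family of load $\ell<c_{k+1}/2=4c_k$
catches $E$, then Lemma~\ref{split} with $a=\eta'/\sqrt2$ yields $\eta'<\sqrt2\,\ell-\eta'$.
Hence $\psi_{k+1}(E)\geq\min(\sqrt2\,\eta',4c_k)$.
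\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
Write $\psi_k^p$ to show the dependence on $p$. Fix a nonprincipal ultrafilter $\UU$ on $\nset$
and define a submeasure by
\[
  \nu(E)=\lim_{p\to\UU}\min(1,\psi_1^p(E)).
\]
Below, ``for most $p$'' refers to $\UU$. Property (i) follows from Lemma~\ref{cylinder}.

(ii) We may assume that $\eta<\frac12$ and, after subdividing the sets $P_j$, that
$E[z,\beta_j]$ is the same set $F_j$ for all $z\in P_j$. Then $E\cap P_j=F_j\cap P_j$. For most $p$
we have $\psi_1^p(F_j)<\sqrt2\,\eta$ for all $j$. Apply Lemma~\ref{split} to $F_j$ and $\beta_j$,
with $D=\emptyset$ and with $a<0$ close to $0$. Since $F_j[z,\beta_j]=F_j$, we get a $1$-family of
load less than $2\eta$ that catches $F_j$ and whose traps begin after $\beta_j$. We may therefore
intersect their triggers with $P_j$. As the sets $P_j$ are disjoint, all these families together
have load less than $2\eta$, and they catch $E\cap\bigcup_jP_j$.

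(iii) Choose $k\in\nset$ with $2^{-k}\leq\eps$ and put $K(\eps)=8c_k^2N_k$. Let $j$ be least such
that $2^{j/2}\eta\geq2c_k$. Then $2^j<8c_k^2/\eta^2$, so $n\geq2^jN_k$. The $n$ holes witnessing
the porosity of $E$ have finitely many sections. Hence for most $p>k$ they are
$(\psi_1^p,\eta)$-holes, and thus $(\psi^p_{k+1},\eta)$-holes. By $j$ rounds of Lemma~\ref{merge},
the union of any $2^j$ consecutive ones is a $(\psi^p_{k+1},2c_k)$-hole. So $E$ is caught by one
trap of level $k$ with $N_k$ windows and trigger $T$. Its weight is $2^{-k}$.

(iv) Otherwise there is $p>k$ such that each of the $16^k$ sets is caught by a $1$-family of load
less than $2^{-k}$. All traps in these families have levels above $k$. Together they form a
$k$-family of load less than $c_k$ that catches $T$, contrary to Lemma~\ref{main}.
\end{proof}

\section{The submeasure: exhaustivity}\label{sec:exh}
From now on $\nu$ is the submeasure of Theorem~\ref{core}. The following proof resembles a density
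theorem: given an open set, the points outside it that see a large section of it at many
successive stages form a porous set.
\begin{thm}\label{exh}
$\nu$ is exhaustive.
\end{thm}
\begin{proof}
We prove by induction on $\delta\leq\kappa$ that $\nu$ is exhaustive on $\BB_\delta$.
The case $\delta=0$ is trivial. For the successor step, let $E_i\in\BB_{\delta+1}$ be disjoint.
For $t\in A_\delta$ let $E_i^t$ consist of the points that fall into $E_i$ when their coordinate
$\delta$ is changed to $t$. For each $t$ these sets form a disjoint sequence in $\BB_\delta$, and
$E_i\subs\bigcup_tE_i^t$. Hence $\nu(E_i)\to0$.

Let $\delta$ be a limit, let $\seq{U_i}$ be an increasing sequence in $\BB_\delta$, and let
$0<\eps<1$. Fix $n\geq K(\eps)/\eps^2$. For $\beta<\delta$ the sets
\[
  W(i,\beta)=\{z:\nu(U_i[z,\beta])>\eps\}
\]
belong to $\BB_\beta$ and increase with $i$. Put $\beta_0=0$. Given $\beta_j<\delta$, where $j<n$,
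use the induction hypothesis to find $i_j$ such that
\begin{equation}\label{egorov}
  \nu\bigl(W(i,\beta_j)\setminus W(i_j,\beta_j)\bigr)\leq\eps/n\quad\text{for all }i,
\end{equation}
and then choose $\beta_{j+1}\in(\beta_j,\delta)$ with $U_{i_j}\in\BB_{\beta_{j+1}}$. Since $\nu(T)=1$,
the set
\[
  H_j=U_{i_j}\cup\bigl(T\setminus W(i_j,\beta_j)\bigr)
\]
is a $(\nu,\eps)$-hole in $[\beta_j,\beta_{j+1})$. By Theorem~\ref{core}(iii), the set
$X=T\setminus\bigcup_{j<n}H_j$ satisfies $\nu(X)\leq\eps$.

Let $i^*=\max_ji_j$ and let $i$ be arbitrary. Let $P_j\in\BB_{\beta_j}$ be the set of points $z$ for
which $j$ is the least index with $z\notin W(i,\beta_j)$. A point outside $X\cup U_{i^*}$ lies outside
some $W(i_j,\beta_j)$. Therefore
\[
  U_i\setminus U_{i^*}\subs X\cup\bigcup_{j<n}\bigl(W(i,\beta_j)\setminus W(i_j,\beta_j)\bigr)
  \cup\Bigl(U_i\cap\bigcup_{j<n}P_j\Bigr).
\]
By~\eqref{egorov} and Theorem~\ref{core}(ii), $\nu(U_i\setminus U_{i^*})\leq\eps+\eps+2\eps$.
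\end{proof}

\subsection*{The forcing}
Let $\alg(\kappa)$ be the Maharam algebra that Theorem~\ref{completion} associates with $\nu$.
We do not distinguish a clopen set from its class in $\alg(\kappa)$, nor from its
reinterpretation in a larger model. A filter $G\subs\alg(\kappa)$ generic over the ground model
$V$ determines a point $g\in T$ such that, for $C\in\BB$, $g\in C$ if and only if $C\in G$.
\begin{lem}\label{reading}
\begin{enum}
\item Every $x\in\Cset\cap V[G]$ equals $f(g)$ for some continuous $f:T\to\Cset$ coded in $V$.
\item Cofinalities, $\bb$ and $\dd$ are the same in $V$ and $V[G]$. If $\abs\kappa\leq\cont$, then
so is $\cont$.
\item $\nu$ remains exhaustive on $\BB$ in $V[G]$.
\end{enum}
\end{lem}
\begin{proof}
(i) Given a name $\dot x$, choose $C_n\in\BB$ within distance $2^{-n}$ of the Boolean value of
``$\dot x(n)=1$''. By the Borel--Cantelli Lemma, $x(n)=1\Leftrightarrow g\in C_n$ holds for all but
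finitely many $n$. Correct finitely many $C_n$, and let $f(z)(n)=1$ if and only if $z\in C_n$.

(ii) Every new function in $\Pset$ lies below an old one and, by ccc, every infinite set of old
functions in $V[G]$ is contained in an old set of the same size. This gives the claim about $\bb$
and $\dd$. The claim about $\cont$ follows from (i).

(iii) Exhaustivity says that for each rational $\eps>0$ the tree of finite disjoint sequences of
clopen sets of submeasure above $\eps$ is well-founded. This is absolute.
\end{proof}

\section{No random reals}\label{sec:random}
In this section $\kappa=\omega$. Parts (iii) and (iv) of Theorem~\ref{core} do not balance as they
would for a measure. One of any $M$ pieces of $T$ has submeasure at least about $M^{-1/4}$, while
about $M^{1/2}$ holes of that size already fill up most of $T$. To exploit this, we need a piece
that is large in many sections at once. It is supplied by a concentration inequality.
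\begin{thm}[{Talagrand \cite[Theorem 3.1.1]{Talagrand95}}]\label{conc}
Let $I$ and $J$ be finite nonempty sets, let $\Pr$ be the uniform probability on $J^I$, and let
$\emptyset\neq\mathcal A\subs J^I$ and $h\in\nset$. Say that $\chi\in J^I$ is \emph{$h$-close} to
$\mathcal A$ if there are $\chi',\chi''\in\mathcal A$ such that $\chi(t)\notin\{\chi'(t),\chi''(t)\}$
for fewer than $h$ elements $t\in I$. Then
\[
  \Pr\{\chi:\chi\text{ is not $h$-close to }\mathcal A\}\leq2^{-h}\Pr(\mathcal A)^{-2}.
\]
\end{thm}
\begin{lem}\label{onehole}
Let $f:T\to\Cset$ be continuous, $\beta\in\omega$ and $k\in\nset$. There is a clopen set
$S\subs\Cset$ such that $\lambda(S)\leq2\cdot16^{-k}$ and $\nu(f^{-1}(S)[z,\beta])>2^{-k-2}$ for all
$z\in T$.
\end{lem}
\begin{proof}
Write $M=16^k$ and $\eta=2^{-k-2}$. As $\beta$ is finite, there are only finitely many functions
of the form $S\mapsto\nu(f^{-1}(S)[z,\beta])$, say $\mu_1,\dots,\mu_q$. They are exhaustive
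submeasures on the clopen subsets of $\Cset$. By Theorem~\ref{core}(iv), for each $i$
\begin{equation}\label{pieces}
  \text{every cover of $\Cset$ by $M$ clopen sets has a member $S$ with $\mu_i(S)\geq4\eta$.}
\end{equation}
Choose $h$ with $2^{-h}(qM)^2<1/M$. For $m\in\omega$ let $R_m$ be the union of the cylinders
$\cyl t$ with $\abs t=m$ such that $\mu_i\cyl t>\eta/h$ for some $i$. By Lemma~\ref{branches} the sets
$R_m$ decrease to a finite set. Fix $m$ with $\lambda(R_m)\leq1/M$.

For a colouring $\chi:\{0,1\}^m\to\{1,\dots,M\}$ and a colour $c$ put
\[
  S(\chi,c)=R_m\cup\bigcup\{\cyl t:\chi(t)=c\},\qquad
  \mathcal A_{i,c}=\{\chi:\mu_i(S(\chi,c))\leq\eta\}.
\]
\begin{claim}
$\Pr(\mathcal A_{i,c})<1/(qM)$ for all $i$ and $c$.
\end{claim}
\begin{cproof}
By symmetry the probability does not depend on $c$. Suppose that it is at least $1/(qM)$ for some $i$.
By Theorem~\ref{conc} and the choice of $h$, some $\chi$ is $h$-close to all $M$ sets
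$\mathcal A_{i,c}$. For each $c$, the set $S(\chi,c)$ is then covered by two sets $S(\chi',c)$ and
$S(\chi'',c)$ with $\chi',\chi''\in\mathcal A_{i,c}$, together with fewer than $h$ cylinders of length
$m$ lying outside $R_m$. So $\mu_i(S(\chi,c))\leq3\eta$ for all $c$, contrary to~\eqref{pieces}.
\end{cproof}
Hence some $\chi$ belongs to none of the sets $\mathcal A_{i,c}$. Let $c$ be its least frequent colour
and $S=S(\chi,c)$.
\end{proof}
\begin{thm}\label{prikry}
The Maharam algebra $\alg(\omega)$ is atomless and adds neither a Cohen nor a random real.
\end{thm}
\begin{proof}
Let $y\in T\cap V$. By Theorem~\ref{core}(i), the set $\{z:z\rest(n+1)=y\rest(n+1)\}$ is
$(\nu,\frac12,n)$-porous, so its submeasure tends to $0$. Hence $g\notin V$ is forced and the algebra
is atomless. Being $\Pset$-bounding, it adds no Cohen real.

Work in $V$. Let $f:T\to\Cset$ be continuous and $\eps>0$. Choose $k\in\nset$ with
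$32K(\eps)4^{-k}\leq\eps$, and put $\eta=2^{-k-2}$ and $n=K(\eps)/\eta^2=16K(\eps)4^k$.
Let $\beta_0=0$. Given $\beta_j$, let $S_j$ be the set provided by Lemma~\ref{onehole} for $\beta_j$,
and choose $\beta_{j+1}>\beta_j$ with $f^{-1}(S_j)\in\BB_{\beta_{j+1}}$. Then $f^{-1}(S_j)$ is a
$(\nu,\eta)$-hole in $[\beta_j,\beta_{j+1})$. By Theorem~\ref{core}(iii), the set
$S=\bigcup_{j<n}S_j$ satisfies
\[
  \nu(T\setminus f^{-1}(S))\leq\eps,\qquad\lambda(S)\leq2n\,16^{-k}\leq\eps.
\]
Let $Z_i$ be such a set for $\eps=2^{-i}$. By the Borel--Cantelli Lemma, $f(g)\in Z_i$ for all but
finitely many $i$. So $f(g)$ belongs to $\bigcap_j\bigcup_{i>j}Z_i$, a Lebesgue null set coded in $V$.
By Lemma~\ref{reading}(i), no real of $V[G]$ is random over $V$.
\end{proof}
This answers Prikry's question in ZFC. The example is a Suslin forcing: one may take as conditions
the Cauchy sequences in the countable algebra $\BB$ that have a nonzero limit, and then both the
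order and incompatibility are Borel.

\section{Dominated sets in the extension}\label{sec:dom}
In this section $\kappa$ is a regular uncountable cardinal. For $\alpha<\kappa$ let $\alg_\alpha$ be
the metric closure of $\BB_\alpha$ in $\alg(\kappa)$. By Theorem~\ref{completion} it is a complete
subalgebra. Put
\[
  V_\alpha=V[G\cap\alg_\alpha].
\]
These models increase with $\alpha$, and $g\rest\alpha\in V_\alpha$. A continuous map $T\to\Cset$
depends on countably many coordinates. So by Lemma~\ref{reading}(i), every real of $V[G]$ belongs
to some $V_\alpha$. All statements below are meant in $V[G]$.

Theorem~\ref{core}(ii) gives a Borel--Cantelli Lemma over $V_\alpha$.
\begin{lem}\label{BC}
Let $\seq{C_i:i\in\nset}\in V_\alpha$ be a sequence of clopen subsets of $T$ that are independent of
the coordinates below $\alpha$. If $\sum_i\nu(C_i)<\infty$, then $g\in C_i$ for only finitely many $i$.
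\end{lem}
\begin{proof}
Dropping finitely many terms and taking unions of finite blocks, we may assume that
$\nu(C_i)\leq2^{-i}$. Choose $\alg_\alpha$-names $\dot C_i$ that are forced to have these properties,
and work in $V$. Fix $i$. There are a countable partition of unity $\seq{b_j}$ in $\alg_\alpha$ and
clopen sets $D_j$, independent of the coordinates below $\alpha$ and with $\nu(D_j)\leq2^{-i}$, such
that $b_j$ forces $\dot C_i=D_j$. The Boolean value of ``$\dot g\in\dot C_i$'' is
$a_i=\bigvee_j(b_j\wedge D_j)$.

Each finite part of this join is a metric limit of finite unions $\bigcup_j(P_j\cap D_j)$ with
pairwise disjoint $P_j\in\BB_\alpha$. The section of such a union at $(z,\alpha)$ is $D_j$ when
$z\in P_j$, so by Theorem~\ref{core}(ii) its submeasure is at most $2^{1-i}$. Hence
$\nu(a_i)\leq2^{1-i}$, and $G$ contains $a_i$ for only finitely many $i$.
\end{proof}
\begin{prop}\label{small}
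$\Cset\cap V_\alpha$ has strong measure zero for every $\alpha<\kappa$.
\end{prop}
\begin{proof}
Let $s\in\SEQ$. As the forcing is $\Pset$-bounding, there is a strictly increasing $h\in V$ with
$2^{-h(n)}<s_n$ for all $n\in\nset$. Fix a limit ordinal $\delta\in(\alpha,\kappa)$ and put
$\xi_n=\delta+h(n)$. The string $g(\xi_n)$ has length $h(n)$, so it is enough to show that the
cylinders $\cyl{g(\xi_n)}$ cover $\Cset\cap V_\alpha$.

Let $x\in\Cset\cap V_\alpha$. By Theorem~\ref{core}(i), $H_n=\{z:z(\xi_n)=x\rest h(n)\}$ is a
$(\nu,\frac12)$-hole in $[\xi_n,\xi_{n+1})$. By Theorem~\ref{core}(iii), the sets
$C_m=T\setminus\bigcup_{n\leq m}H_n$ satisfy $\nu(C_m)\to0$. Lemma~\ref{BC}, applied to a
subsequence chosen in $V_\alpha$, shows that $g\notin C_m$ for some $m$. So $x$ extends some
$g(\xi_n)$.
\end{proof}

\subsection*{New reals and gauges}
We now attach to each real outside $V_\alpha$ a gauge whose Hausdorff null sets from $V_\alpha$ it
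avoids.
\begin{lem}\label{gauge}
For every $x\in\Cset\setminus V_\alpha$ there is a gauge $\phi$ with the following property.
If $\seq{t_n:n\in\nset}\in V_\alpha$ is a sequence of binary strings and
$\sum_n\phi(2^{-\abs{t_n}})<\infty$, then $x$ extends $t_n$ for only finitely many $n$.
\end{lem}
\begin{proof}
Write $x=f(g)$ as in Lemma~\ref{reading}(i). For a clopen $S\subs\Cset$ put
\[
  F(S)=f^{-1}(S)[g,\alpha],\qquad\mu(S)=\nu(F(S)).
\]
Both $F$ and $\mu$ belong to $V_\alpha$, and $g\in F(S)$ if and only if $x\in S$.
By Lemma~\ref{reading}(iii), $\mu$ is an exhaustive submeasure in $V[G]$.

For rational $\eps>0$ the tree $\{t:\mu\cyl t>\eps\}$ belongs to $V_\alpha$ and has finitely many
branches, by Lemma~\ref{branches}. Each of them is the only branch through some node, so by
K\"onig's Lemma it belongs to $V_\alpha$. Hence $x$ is not a branch. It follows that
$\mu\cyl{x\rest m}\to0$. As the forcing is $\Pset$-bounding, there is a gauge $\phi$ coded in $V$
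such that
\[
  \mu\cyl{x\rest m}\leq\phi(2^{-m})\quad\text{for all }m.
\]
Given $\seq{t_n}$ as in the statement, let $C_n=F(\cyl{t_n})$ if
$\mu\cyl{t_n}\leq\phi(2^{-\abs{t_n}})$, and $C_n=\emptyset$ otherwise. This sequence satisfies the
hypotheses of Lemma~\ref{BC}, and $g\in C_n$ whenever $x$ extends $t_n$.
\end{proof}
Here is the counterpart of the union theorem \cite[Theorem 7.10]{ZNV}.
\begin{thm}\label{union}
Suppose that $\kappa<\bb$. If $x_\alpha\in\Cset\setminus V_\alpha$ for all $\alpha<\kappa$, then there
is $s\in\SEQ$ such that $\{x_\alpha:\alpha<\kappa\}$ is not $\closs$-dominated.
\end{thm}
\begin{proof}
Let $\phi_\alpha$ be the gauge that Lemma~\ref{gauge} gives for $x_\alpha$ and $V_\alpha$. Choose
$h_\alpha:\nset\to\omega$ with $\phi_\alpha(2^{-h_\alpha(n)})\leq2^{-n}$ for all $n$. Since
$\kappa<\bb$, some strictly increasing $h$ eventually dominates every $h_\alpha$. Put
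$s_n=2^{-h(n)}$. Then
\[
  \sum_n\phi_\alpha(s_n)<\infty\quad\text{for all }\alpha<\kappa.
\]
Suppose that the set is $\closs$-dominated, and take $\seq{t_n}$ from Lemma~\ref{large}. This
sequence is coded by a real, so it belongs to some $V_\alpha$. By the choice of $\phi_\alpha$,
the point $x_\alpha$ extends $t_n$ for only finitely many $n$, a contradiction.
\end{proof}
\begin{coro}\label{chain}
Suppose that $\kappa<\bb$. A subset of $\Cset$ or of $\Rset$ has strong measure zero if and only if
it is contained in $V_\alpha$ for some $\alpha<\kappa$.
\end{coro}
\begin{proof}
For $\Cset$, combine Proposition~\ref{small} and Theorem~\ref{union}. Let $\pi:\Cset\to[0,1]$ be
given by binary expansion. It is Lipschitz, and the preimage of an interval shorter than $2^{-m}$
is covered by two cylinders of length $m$. So $Y\subs[0,1]$ has strong measure zero if and only if
$\pi^{-1}(Y)$ does. Also, $x\in V_\alpha$ if and only if $\pi(x)\in V_\alpha$. This settles the case
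of $[0,1]$. The line is a countable union of integer translates of $[0,1]$, and $\kappa$ has
uncountable cofinality.
\end{proof}

\section{Cardinal invariants}\label{sec:invar}
\subsection*{Fremlin's problem}
\begin{thm}\label{invar}
Let $\kappa<\bb$ be a regular uncountable cardinal. Then $\alg(\kappa)$ preserves cofinalities and
the values of $\bb$, $\dd$ and $\cont$, and for $X=\Cset$ and $X=\Rset$ it forces
\[
  \add\smz(X)=\cov\smz(X)=\non\smz(X)=\cof\smz(X)=\kappa.
\]
\end{thm}
\begin{proof}
The preservation is Lemma~\ref{reading}(ii). In particular $\kappa<\bb$ holds in $V[G]$.
By Corollary~\ref{chain}, the increasing chain $\seq{X\cap V_\alpha:\alpha<\kappa}$ is a base of
$\smz(X)$. Hence $\cof\smz(X)\leq\kappa$ and, as $\kappa$ is regular, $\add\smz(X)\geq\kappa$.
The other two invariants lie between these.
\end{proof}
\begin{coro}\label{fremlin}
It is relatively consistent with ZFC that $\cof\smz(\Rset)=\omega_1$ and $\bb=\cont=\omega_2$.
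In particular, none of $\bb$, $\dd$, $\non\MM$, $\cof\MM$ and $\cof\NN$ is a provable lower bound
for $\cof\smz(\Rset)$, where $\MM$ is the meager ideal.
\end{coro}
\begin{proof}
Force with $\alg(\omega_1)$ over a model of $\bb=\cont=\omega_2$. All the listed cardinals are at
least $\bb$.
\end{proof}

\subsection*{Lower bounds}
The inequality $\bb>\omega_1$ cannot be avoided. This follows from Rothberger's construction of
concentrated sets~\cite{Rothberger}; we include the short argument without claiming novelty.
\begin{prop}
If $\bb\leq\non\smz$, then $\cof\smz>\bb$. In particular, $\cof\smz=\omega_1$ implies $\bb>\omega_1$.
\end{prop}
\begin{proof}
Let $Q\subs\Cset$ consist of the eventually zero sequences. For $x\notin Q$ let $e_x\in\Pset$
enumerate $\{n:x(n)=1\}$ increasingly. Let $\seq{h_\alpha:\alpha<\bb}$ be unbounded and increasing
with respect to eventual domination, and let $X_\alpha\in\smz$ for $\alpha<\bb$. The set
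$\{x\notin Q:e_x\geq h_\alpha\}$ contains a perfect set, so it has a point $x_\alpha\notin X_\alpha$.

If $U\supseteq Q$ is open, then $\{e_x:x\notin U\}$ is compact and thus bounded. So fewer than $\bb$
of the points $x_\alpha$ lie outside $U$, and these form a set of strong measure zero. Given
$s\in\SEQ$, use the even terms to cover $Q$ by open sets and the odd terms to cover the remaining
points $x_\alpha$. Thus $\{x_\alpha:\alpha<\bb\}$ belongs to $\smz$ and is contained in no $X_\alpha$.
\end{proof}
The inequalities $\cov\NN\leq\cov\smz\leq\cof\smz$ and $\cov\MM\leq\non\smz\leq\cof\smz$ hold in ZFC,
see~\cite{BJ}. Together with Corollary~\ref{fremlin}, they decide for every entry of Cicho\'n's
diagram but one whether it is a lower bound for $\cof\smz$.
\begin{question}
Is $\cof\smz<\non\NN$ relatively consistent?
\end{question}
The answer would be positive if $\alg(\omega_1)$ added no random real, for one could then force
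over a model of $\add\NN>\omega_1$. We do not know if this is so: the proof of Lemma~\ref{onehole}
uses that $\beta$ is finite.

\end{document}
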